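\documentclass[11pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\DeclareMathOperator{\diver}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Dt}{\mathrm{D}_t}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bv}{\boldsymbol{v}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\cc}{\mathfrak{c}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{mydef}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rk}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Global regularity and implosion]{Global Regularity and Implosion for the
Compressible Navier--Stokes Equations with Nonlinear Density-Dependent
Viscosities and Spherical Symmetry}
\author{Claude}
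\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study spherically symmetric solutions of the three-dimensional barotropic
compressible Navier--Stokes equations with pressure $A\rho^\gamma$,
Bresch--Desjardins viscosities of order $\rho^\delta$, and far-field vacuum.
Chen, Zhang, and Zhu proved global regularity for large data when
$7-2\sqrt{10}<\delta<1$ and $1<\gamma<6\delta-3$. We extend their theorem to
$\frac23<\delta<1$ and $1<\gamma\le6\delta-3$; the bound $\frac23$ is optimal.
We then show that some restriction on $\gamma$ is necessary: for every
$\delta\in(\frac23,1)$ and all large $\gamma$, there are smooth data of finite
mass and energy whose solution implodes in finite time. The singularity is
modeled on an exact smooth self-similar solution in which inertia, pressure, and
viscosity have the same order.
\end{abstract}

\maketitle
\tableofcontents

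\section{Introduction}

We consider the compressible Navier--Stokes system (\textbf{CNS}) in $\R^3$:
\begin{equation}\label{cns}
\begin{cases}
\rho_t+\diver(\rho\bu)=0,\\
(\rho\bu)_t+\diver(\rho\bu\otimes\bu)+A\nabla\rho^\gamma
=2a_1\diver\big(\rho^\delta D(\bu)+(\delta-1)\rho^\delta\diver\bu\,\mathbb I_3\big).
\end{cases}
\end{equation}
Here $\rho$ is the density, $\bu$ is the velocity, $D(\bu)$ is the symmetric part
of $\nabla\bu$, and $A,a_1>0$ and $\gamma>1$ are constants. The viscosity
coefficients obey the Bresch--Desjardins (BD) relation \cite{BD}, and the bulk
viscosity is nonnegative exactly when $\delta\ge\frac23$. We look for solutions
\begin{equation}\label{ic}
(\rho,\bu)=\Big(\rho(t,r),u(t,r)\frac{\bx}{r}\Big),\quad r=|\bx|,\qquad
(\rho,\bu)|_{t=0}=(\rho_0,\bu_0),\qquad
\lim_{r\to\infty}(\rho,\bu)=(0,\boldsymbol0).
\end{equation}

For constant viscosities, smooth solutions can implode at the origin, as shown by
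Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} and
Buckmaster--Cao-Labora--G\'omez-Serrano \cite{BCG}. Chen--Liu--Zhu \cite{CLZ}
extended this to viscosities of order $\rho^\delta$ for a range of exponents
$\delta<\frac12$. In these works the profile solves the Euler equations and the
viscosity is a perturbation.

Under the BD relation, the known results at the origin point the other way.
Global classical solutions with large spherically symmetric data were obtained by
Huang--Meng--Zhang \cite{HMZ} in a ball and by Lei \cite{Lei} in a ball and in the
whole space. For problem \eqref{cns}--\eqref{ic}, Chen--Zhang--Zhu \cite{CZZ}
proved global well-posedness when
\begin{equation}\label{old}
7-2\sqrt{10}<\delta<1,\qquad 1<\gamma<6\delta-3,
\end{equation}
and, in two dimensions, for all $\delta\in(\frac12,1)$ and all $\gamma>1$. For
densities bounded away from zero, Lei--Liang \cite{LL} reached
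$7-2\sqrt{10}<\delta\le1$ and $\gamma\le6\delta-3+\varepsilon_0$, with
$\varepsilon_0>0$ depending on the data. For $\delta>1$, Huang--Li proved global
regularity in a range of exponents \cite{HL2} and found cavitation at the boundary
of a ball \cite{HL1}.

The two restrictions in \eqref{old} have different origins. The number
$7-2\sqrt{10}\approx0.675$ comes from an $L^p$-estimate of the velocity with
$p>3$. The number $6\delta-3$ comes from scaling. Set
\begin{equation}\label{akappa}
a=\frac1{\gamma-\delta},\qquad\kappa=\frac{1+a(1-\delta)}2 .
\end{equation}
System \eqref{cns} is invariant under
$(\rho,\bu)\mapsto(\lambda^a\rho,\lambda^{1-\kappa}\bu)(\lambda t,\lambda^\kappa\bx)$,
which multiplies the energy by $\lambda^{a(6\delta-3-\gamma)/2}$. Thus the problem
is energy-critical at $\gamma=6\delta-3$.

It is natural to ask whether, as in two dimensions, global regularity holds for
all $\delta\in(\frac23,1)$ and all $\gamma>1$. We show that the restriction
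$\delta>7-2\sqrt{10}$ can be removed, but that the answer is negative: implosion
occurs for all large $\gamma$. To our knowledge, this is the first implosion
result for \eqref{cns} with nonnegative bulk viscosity. It rests on a backward
self-similar solution of the viscous system itself. For nonexistence results on
such solutions in other models, see Germain--Iwabuchi--L\'eger \cite{GIL}.

The main theorems are stated in \S\ref{s2}. In \S\ref{s3} we reformulate the
system, recall what is needed from \cite{CZZ}, and describe the strategy. Global
regularity is proved in \S\ref{s4}--\S\ref{s5}. The self-similar solution is
constructed in \S\ref{s6}, its linearization is studied in \S\ref{s7}, and the
imploding solutions of finite mass are obtained in \S\ref{s8}.

\section{Main Theorems}\label{s2}

We use the classes of data and solutions of \cite{CZZ}. Write $f\in D^{j,p}$ if
$\nabla^jf\in L^p(\R^3)$, and $D^j=D^{j,2}$. Spherically symmetric data are called
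\emph{admissible} if
\begin{equation}\label{data}
\begin{gathered}
0<\rho_0\in L^1,\quad\nabla\rho_0^{\delta-1}\in D^{1,3}\cap D^2,\quad
\nabla\rho_0^{\frac{\delta-1}2}\in L^6,\quad\nabla\rho_0^{\gamma-1}\in H^2,\quad
\bu_0\in H^3,\\
\rho_0^{\frac{\delta-1}2}\nabla\bu_0,\quad\rho_0^{\delta-1}\Delta\bu_0,\quad
\rho_0^{\frac{\delta-1}2}\nabla(\rho_0^{\delta-1}\Delta\bu_0)\in L^2 .
\end{gathered}
\end{equation}
For such data, $\rho_0$ and $\nabla\rho_0^{\delta-1}$ are bounded
\cite[Remark 2.4]{CZZ}.

\begin{mydef}\label{reg}
A distributional solution of \eqref{cns}--\eqref{ic} on $[0,T]$ is \emph{regular} if
\begin{gather*}
0<\rho\in C_tL^1\cap L^\infty_{t,\bx},\qquad\nabla\rho^{\gamma-1}\in C_tH^2,\qquad
\nabla\rho^{\delta-1}\in C_t(L^\infty\cap D^{1,3}\cap D^2),\\
\nabla\rho^{\frac{\delta-1}2}\in C_tL^6,\qquad\bu\in C_tH^3\cap L^2_tD^4,\qquad
\bu_t\in C_tH^1\cap L^2_tD^2,\\
\rho^{\frac{\delta-1}2}\nabla\bu,\ \rho^{\delta-1}\nabla^2\bu,\
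\rho^{\delta-1}\nabla^3\bu\in C_tL^2,\quad
\rho^{\frac{\delta-1}2}\nabla\bu_t\in L^\infty_tL^2,\quad
\bu_{tt},\ \rho^{\delta-1}\nabla^4\bu\in L^2_tL^2 .
\end{gather*}
\end{mydef}

\subsection{Global solutions for the whole range of viscosity exponents}

\begin{thm}\label{global}
Let $\frac23<\delta<1$ and $1<\gamma\le6\delta-3$. For all admissible data and all
$T>0$, problem \eqref{cns}--\eqref{ic} has a unique regular solution on $[0,T]$.
It is classical for $t>0$, it conserves mass and momentum, and its density has a
positive lower bound on compact sets.

The same holds for $\gamma\le6\delta-3+\varepsilon_0$, where $\varepsilon_0>0$
depends only on $(A,a_1,\delta)$ and on an upper bound $E$ for
$\|\rho_0\|_{L^1}+\|(\rho_0,\bu_0,\nabla\rho_0^{\delta-1})\|_{L^\infty}$.
\end{thm}

\begin{rk}
The condition $\delta>\frac23$ is optimal. If $\nabla\rho_0^{\delta-1}$ is bounded,
then $\rho_0\ge c(1+r)^{-1/(1-\delta)}$, so there are no admissible data when
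$\delta\le\frac23$.
\end{rk}

\subsection{Implosion for large adiabatic exponents}

\begin{thm}\label{blow}
There is an absolute constant $\gamma_0$ such that the following holds for
$\frac23<\delta<1$ and $\gamma\ge\gamma_0$, with $(a,\kappa)$ given by
\eqref{akappa}.
\begin{enumerate}
\item[(i)] System \eqref{cns} has a smooth spherically symmetric solution on
$(-\infty,0)\times\R^3$ of the form
\[
\rho^*=|t|^{-a}R(\xi),\qquad u^*=|t|^{\kappa-1}U(\xi),\qquad\xi=r|t|^{-\kappa},
\]
with $R\asymp(1+\xi)^{-a/\kappa}$, $|U|\le C(1+\xi)^{1-1/\kappa}$, and
$U'(0)=-\frac a3$.
\item[(ii)] There are admissible data with $\rho_0\in C^\infty$ and
$\bu_0\in C^\infty_{\rm c}$, and a time $T<\infty$, such that the regular solution
exists on $[0,T)$ and, as $\tau=T-t\to0$,
\[
\tau^a\rho(t,\tau^\kappa\xi)\to R(\xi),\qquad
\tau^{1-\kappa}u(t,\tau^\kappa\xi)\to U(\xi)
\]
locally uniformly in $\xi\ge0$. In particular, $\rho(t,0)\to\infty$ and
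$\|\bu(t)\|_{L^\infty}\to\infty$.
\end{enumerate}
\end{thm}

\begin{rk}
Part (i) is proved for $\delta=\frac23$ and $\delta=1$ as well. We do not compute
$\gamma_0$, and we do not decide whether all admissible data give global solutions
when $6\delta-3<\gamma<\gamma_0$. Profiles of the kind constructed here do not
exist for $2\le\gamma\le10$; see Remark \ref{noprofile}.
\end{rk}

\section{Notations, Reformulations, and Main Strategies}\label{s3}

\subsection{Notations and reformulation}
We write $f\asymp g$ if $C^{-1}g\le f\le Cg$. For noninteger $l$, $C^l$ denotes the
parabolic H\"older space $C^{l,l/2}$ when the function depends on time. Integrals in
$r$ are over $(0,\infty)$ unless limits are shown.

After rescaling $t$ and $\bx$, we may assume $A\gamma=2a_1\delta=1$. Set
\[
\nu=\rho^{\delta-1},\quad k=\rho^{\gamma-\delta},\quad w=\rho^{\delta-2}\rho_r,\quad
v=u+w,\quad\Dt=\partial_t+u\partial_r,\quad M=\int_0^r\rho\,r'^2\dd r'.
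\]
The function $v$ is the effective velocity, and $\bv,\bw$ denote the corresponding
vector fields. The continuity equation gives $\Dt M=0$ and
\begin{equation}\label{eqrho}
\rho_t+\diver(\rho\bv)=\diver(\nu\nabla\rho).
\end{equation}
Given the continuity equation, the momentum equation is equivalent to each of
\begin{align}
\Dt u&=\nu\Big(u_r+\frac{2u}r\Big)_r+w\Big(\delta u_r-2(1-\delta)\frac ur\Big)-kw,
\label{equ}\\
\Dt v&=k(u-v).\label{eqv}
\end{align}
The energy and its dissipation, including the BD terms, are
\[
\mathcal E=\int(\rho+\rho u^2+\rho v^2+\rho^\gamma)r^2\dd r,\qquad
\mathcal D=\int\big(\rho^\delta(r^2u_r^2+u^2)+\rho^{\gamma+\delta-3}r^2\rho_r^2\big)\dd r .
\]

\subsection{Known results}

\begin{prop}[\cite{CZZ}]\label{known}
Let $\frac23<\delta<1$ and $\gamma>1$, and let the data be admissible.
\begin{enumerate}
\item[(i)] There is a unique regular solution on a maximal interval $[0,T_*)$, and
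it is spherically symmetric.
\item[(ii)] $\mathcal E(t)+\int_0^t\mathcal D\dd t'\le C(\delta,\gamma)\mathcal E(0)$
for $t<T_*$, with $C$ locally bounded.
\item[(iii)] Let $T\le T_*$ be finite, and suppose that
\begin{equation}\label{three}
\|\rho\|_{L^\infty(0,T;L^\infty)}+\|v\|_{L^\infty(0,T;L^\infty)}
+\|\rho^{1-\delta}u\|_{L^2(0,T;L^\infty)}\le C_1 .
\end{equation}
Then $T<T_*$, and the norms in Definition \ref{reg} are bounded in terms of
$(C_1,T,\delta,\gamma)$ and the norms in \eqref{data}. The solution has the further
properties listed in Theorem \ref{global}.
\item[(iv)] If \eqref{old} holds, then $T_*=\infty$.
\end{enumerate}
\end{prop}

Parts (i) and (iv) are Theorems 3.2 and 2.1 of \cite{CZZ}. Part (ii) consists of the
mass, energy, and BD estimates \cite[Lemmas 4.2--4.3]{CZZ}, which need only
$\delta>\frac23$. Part (iii) is what is proved in \cite[\S6--\S8]{CZZ}. Those
sections are written under the standing assumption \eqref{old}, but they use it only
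through $\delta>\frac23$ and through Lemmas 4.9, 5.5, and 6.1 of that paper, which
are the three bounds in \eqref{three}.

\subsection{Main strategies}
For Theorem \ref{global}, we avoid $L^p$-estimates of $u$ with $p>3$. Equation
\eqref{eqv} is an ODE along particle paths, so it can be multiplied by a negative
power of $M$ at no cost. The resulting weighted $L^2$-bound on $v$ is subcritical
for \eqref{eqrho}, and De Giorgi's iteration bounds $\rho$. We then show, for all
$\gamma\ge\frac43\delta$, that a bound on $\rho$ implies \eqref{three}.

For Theorem \ref{blow}, we shoot from the origin in the self-similar ODE, with the
central density as the parameter. The profile has a compression front. Behind a weak
front the density falls and then rises again, whereas behind a strong front it never
rises again. Between these cases lies a profile that decays at infinity. The guiding
picture, which the proof does not use, is the collapse of a cavity in a nearly
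incompressible liquid \cite{Ray,Hun}.

The self-similar solution has infinite mass, so we cut it off and correct the data
in finitely many directions. This general scheme is that of \cite{MRRS,BCG}. Here it
is carried out in Lagrangian coordinates, where \eqref{cns} becomes a scalar
parabolic equation coupled to an ODE.

\section{Global Upper Bound of the Density}\label{s4}

In this section $\frac23<\delta<1$, $\gamma>1$, and
$\frac{13\delta-4}5\le\gamma\le6\delta-2$. Constants $C_0$ depend only on
$(\delta,\gamma,E)$ and are uniform for $\gamma\ge6\delta-3$. Put
\[
\theta=\tfrac45(3\delta-2),\qquad\mu=\gamma-6\delta+3>-\tfrac52\theta,\qquad
\bar\rho(t)=\max\Big\{1,\sup_{[0,t]\times\R^3}\rho\Big\}.
\]

\begin{lem}\label{point}
We have $r\rho^{2\delta-1}\le C_0$ and $r^2\rho^\delta\le C_0M^{1/2}$.
\end{lem}

\begin{proof}
The function $f=\rho^{\delta-1/2}$ vanishes at infinity, and
$f_r=(\delta-\frac12)\rho^{1/2}w$. Hence $\int r^2f_r^2\dd r\le C\mathcal E$. The
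Cauchy--Schwarz and Hardy inequalities give $rf^2+\int f^2\dd r\le C\mathcal E$. The
second bound follows from the Cauchy--Schwarz inequality and
\[
r^2\rho^\delta=\int_0^r(r'\rho^{1/2})\big(2f+\delta r'\rho^{1/2}w\big)\dd r'.\qedhere
\]
\end{proof}

The first bound of Lemma \ref{point} holds for every $\gamma>1$, with a constant
depending on $(\delta,\gamma,\mathcal E(0))$. We use it again in \S\ref{s8}.

\begin{lem}\label{weighted}
Let $B(t)=\int M^{-2/5}\rho v^2r^2\dd r$. Then
\[
B(t)\le C_0(1+\iota t)+C_0\int_0^t\bar\rho^{\,(\theta+\mu)_+}\mathcal D\dd t',
\]
where $\iota=0$ if $\gamma\ge3\delta-1$ and $\iota=1$ otherwise.
\end{lem}

\begin{proof}
Since $\dd M=\rho r^2\dd r$ and $v_0$ is bounded, $B(0)\le C_0$. By \eqref{eqv},
$\Dt(v^2)\le ku^2$. As $\Dt M=0$, Lemma \ref{point} gives
\[
B'\le\int Ju^2\dd r,\qquad
J:=M^{-2/5}\rho^{\gamma+1-\delta}r^2\le C_0\rho^{\gamma+1-9\delta/5}r^{2/5}.
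\]
Where $\rho\ge1$, we use $r\le C_0\rho^{1-2\delta}$ to obtain
$J\le C_0\rho^{\theta+\mu}\rho^\delta$. Where $\rho\le1$, the assumption
$\gamma\ge\frac{13\delta-4}5$ gives
$J\le C_0(\rho^\delta)^{4/5}(\rho r^2)^{1/5}\le C_0(\rho^\delta+\rho r^2)$. If moreover
$\gamma\ge3\delta-1$, then $J\le C_0M^{1/10}\rho^{\gamma+1-2\delta}\le C_0\rho^\delta$
there. Now integrate in time and use Proposition \ref{known}(ii).
\end{proof}

\begin{lem}\label{dg}
With $B^*=\sup_{[0,t]}B$, we have $\bar\rho(t)^{\theta+\mu/15}\le C_0(1+B^*)$.
\end{lem}

\begin{proof}
Fix $t$ and write $\bar\rho=\bar\rho(t)$ and $\bar\nu=\bar\rho^{\,\delta-1}$. We may
assume $\bar\rho>2\bar\rho(0)$. For $j\ge0$, let
\[
f_j=\Big(\frac\rho{\bar\rho}-\frac34+2^{-j-2}\Big)_+,\qquad
I_j=\sup_{[0,t]}\|f_j\|_{L^2}^2+\bar\nu\int_0^t\|\nabla f_j\|_{L^2}^2\dd t'.
\]
Each $f_j$ vanishes initially and is supported in $\{\rho\ge\bar\rho/2\}$.
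Proposition \ref{known}(ii) gives $I_0\le C_0\bar\rho^{\,-\gamma}$. Testing
\eqref{eqrho} with $f_j$ and using $\nu\ge\bar\nu$, we find
\[
I_j\le C\bar\nu^{-1}\int_0^t\!\!\int_{\{f_j>0\}}v^2r^2\dd r\dd t'.
\]
A radial function $f\ge0$ satisfies $rf^2\le C\|\nabla f\|_{L^2}^2$ and
$r^2f^2\le C\|f\|_{L^2}\|\nabla f\|_{L^2}$. Hence
\[
r^{6/5}f^{32/15}=(rf^2)^{14/15}(r^2f^2)^{2/15}
\le C\|\nabla f\|_{L^2}^2\|f\|_{L^2}^{2/15}.
\]
Since $M\le\bar\rho r^3$, we also have $\int\rho v^2r^{4/5}\dd r\le\bar\rho^{\,2/5}B^*$.
On $\{f_j>0\}$ we have $f_{j-1}\ge2^{-j-2}$. Therefore
\[
I_j\le\frac{C8^j}{\bar\nu\bar\rho}\int_0^t\!\!\int\rho v^2f_{j-1}^{32/15}r^2\dd r\dd t'
\le C8^j\bar\rho^{\,7/5-2\delta}B^*I_{j-1}^{16/15}.
\]
If $\bar\rho^{\,7/5-2\delta}B^*I_0^{1/15}$ were below a small absolute constant, then
$I_j\to0$, and so $\rho\le\frac34\bar\rho$ on $[0,t]$. This is impossible. The claim
follows because $2\delta-\frac75+\frac\gamma{15}=\theta+\frac\mu{15}$.
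\end{proof}

\begin{lem}\label{upper}
There is $\varepsilon_0=\varepsilon_0(\delta,E)\in(0,1)$ such that, if
$\mu\le\varepsilon_0$, then $\rho$ is bounded on $[0,T)\times\R^3$ for every finite
$T\le T_*$.
\end{lem}

\begin{proof}
Let $X=\bar\rho^{\,\theta+\mu/15}$; the exponent is positive. Lemmas \ref{weighted}
and \ref{dg} give
\[
X(t)\le C_0(1+\iota t)+C_0\int_0^t\bar\rho^{\,\mu_+}X\mathcal D\dd t'.
\]
If $\mu\le0$, Gr\"onwall's inequality applies, since $\int\mathcal D\dd t\le C_0$. If
$\mu>0$, then $\iota=0$. As long as $\bar\rho^{\,\mu}\le2$, Gr\"onwall's inequality
gives $\bar\rho\le C_1$, with $C_1\ge\bar\rho(0)$ independent of $t$ and $\mu$. Choose
$\varepsilon_0$ with $C_1^{\varepsilon_0}<2$ and use the continuity of $\bar\rho$.
\end{proof}

\section{Global Bound of the Effective Velocity}\label{s5}

The following continuation criterion has no upper restriction on $\gamma$.

\begin{lem}\label{crit}
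Let $\frac23<\delta<1$, $\gamma>1$, and $\gamma\ge\frac43\delta$. If $T\le T_*$ is
finite and $\rho\le C_2$ on $[0,T)\times\R^3$, then \eqref{three} holds, with $C_1$
depending only on $(C_2,T,\delta,\gamma)$ and the norms in \eqref{data}.
\end{lem}

\begin{proof}
We divide the proof into two steps.

\smallskip
\textbf{1.} We use an identity from the proof of \cite[Lemma 6.2]{CZZ}, with other
exponents. Let $\ell=\delta$ or $\ell=2(1-\delta)$, and put $\ell'=\ell+\delta-1>0$.
By \eqref{equ} and the continuity equation,
\begin{multline*}
\frac12\frac{\rm d}{{\rm d}t}\int\rho^\ell u^2\dd r
=\int\rho^\ell\Big(-\nu u_r^2-\frac{2\nu uu_r}r+(1-\ell)wuu_r-\frac{2\ell wu^2}r\\
-\frac{2+\ell}2u^2u_r-\frac{\ell u^3}r-\frac{\ell wu^3}{2\nu}-kwu\Big)\dd r .
\end{multline*}
The integrations by parts are valid because $\rho^\ell\nu$ and $w$ are bounded and
$\bu\in H^3$. Add the vanishing integral of
$\frac{4-\ell}6(\rho^\ell u^3)_r+\frac\ell{\ell'}(\rho^\ell\nu u^2/r)_r$ and substitute
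$w=v-u$. This yields
\begin{multline}\label{ident}
\frac12\frac{\rm d}{{\rm d}t}\int\rho^\ell u^2\dd r
+\int\rho^\ell\Big(\nu\Big(u_r^2-\frac{2(1-\delta)}{\ell'}\frac{uu_r}r
+\frac\ell{\ell'}\frac{u^2}{r^2}\Big)+\frac{\ell(1-\ell)}6\frac{u^4}\nu\Big)\dd r\\
=\int\rho^\ell vu\Big((1-\ell)u_r-\ell\frac ur+\frac{\ell(1-\ell)}6\frac{u^2}\nu\Big)\dd r
-\int\rho^\ell kwu\dd r .
\end{multline}
For both values of $\ell$ we have $\ell<1$ and $(1-\delta)^2<\ell\ell'$. So the
second integral on the left controls
$\int\rho^\ell(\nu u_r^2+\nu u^2/r^2+u^4/\nu)\dd r$. Moreover,
\[
\|\rho^\ell u^3\|_{L^\infty}\le\int|(\rho^\ell u^3)_r|\dd r
\le C\int\rho^\ell\Big(\nu u_r^2+\frac{u^4}\nu+\frac{v^2u^2}\nu\Big)\dd r .
\]
Since $2(\gamma-\delta)>\frac13$, H\"older's inequality and the bounds on the mass and
on $\rho$ give $\int k^2\dd r\le C$. With $\bar v(t)=\sup_{[0,t]\times\R^3}|v|$,
Young's inequality turns \eqref{ident} into
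\begin{equation}\label{ell}
\frac{\rm d}{{\rm d}t}\int\rho^\ell u^2\dd r+c\|\rho^\ell u^3\|_{L^\infty}
\le C(1+\bar v^2)\Big(1+\int\rho^\ell u^2\dd r\Big).
\end{equation}

\smallskip
\textbf{2.} Take $\ell=\delta$. Then $\int\rho^\ell u^2\dd r\le\mathcal D$, so
$\int_0^t\|\rho^{\delta/3}u\|_{L^\infty}^3\dd t'\le C(1+\bar v^2)$. Since
$k\le C\rho^{\delta/3}$, equation \eqref{eqv} gives
\[
\bar v(t)\le\bar v(0)+\int_0^t\|ku\|_{L^\infty}\dd t'\le C\big(1+\bar v(t)^{2/3}\big).
\]
Hence $v$ is bounded. Now take $\ell=2(1-\delta)$. Gr\"onwall's inequality in
\eqref{ell} bounds $\rho^{\ell/3}u$ in $L^3(0,T;L^\infty)$, and
$\rho^{1-\delta}\le C\rho^{\ell/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
If $1<\gamma<\frac{13\delta-4}5$, then $\delta>\frac9{13}$ and \eqref{old} holds, so
the theorem is that of \cite{CZZ}. Otherwise
$\gamma\ge\frac{13\delta-4}5\ge\frac43\delta$, and we combine Lemmas \ref{upper} and
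\ref{crit} with Proposition \ref{known}(iii).
\end{proof}

\section{Construction of the Self-Similar Solution}\label{s6}

Let $\delta\in[\frac23,1]$, $\tau=-t>0$, $\xi=r\tau^{-\kappa}$, and
$\sigma=\kappa-\frac a3$. We seek a solution of the form
\[
\rho=\tau^{-a}R(\xi),\qquad R=K^a,\qquad
u=-\frac{ar}\tau q(\xi),\qquad v=-\frac{ar}\tau p(\xi).
\]
A dot denotes the derivative in $z=\log\xi$. The continuity equation, \eqref{eqv}, and
the definition of $v$ become
\begin{equation}\label{ode}
\begin{gathered}
\dot q=1-3q+sg,\qquad s\dot p=-(1-aq)p+K(q-p),\qquad\dot K=Kg,\\
\text{where}\qquad s=\kappa-aq,\qquad N=\xi^2K^{a(1-\delta)},\qquad g=N(q-p).
\end{gathered}
\end{equation}
This system also makes sense for $a=0$. Theorem \ref{blow}(i) follows from the next
proposition, with $U=-a\xi q$ and $\gamma_0=1+1/a_*$.

\begin{prop}\label{profile}
There is an absolute constant $a_*>0$ such that, for $0<a\le a_*$, system \eqref{ode}
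has a solution which is a smooth function of $\xi^2\in[0,\infty)$, with
$q(0)=\frac13$ and
\[
K\asymp(1+\xi)^{-1/\kappa},\qquad|\partial_z^jg|\le C_j,\qquad
|\partial_z^j(q,p)|\le C_j(1+\xi)^{-1/\kappa}\qquad(j\ge0).
\]
\end{prop}

\subsection{Some basic identities}
Let $K_0=e^{-\Lambda}$. At $\xi=0$, system \eqref{ode} has the equilibrium
$(q,p,K)=(\frac13,\frac{K_0}{3-a+3K_0},K_0)$, with two negative eigenvalues and one
zero eigenvalue. By the Briot--Bouquet theorem, exactly one solution analytic in
$\xi^2$ issues from it, and this solution depends continuously on
$(\Lambda,a,\delta)$. It has $g>0$ for small $\xi>0$. Set
\[
Y=Nsp,\qquad\Pi=K^{a\delta}\Big(Y-\frac K{1+a\delta}\Big),\qquad
\vartheta=2-\frac{1-\kappa}s .
\]
Direct differentiation gives
\begin{gather}
\dot Y=\dot K+aY\Big(\frac{2q-\delta}s-\delta g\Big),\qquad
\dot\Pi=aK^{a\delta}Y\,\frac{2q-\delta}s,\label{Y}\\
\partial_z(s^{-2/3}Y)=s^{-2/3}\dot K-\Big(\delta-\frac23\Big)\frac as(1+sg)s^{-2/3}Y,
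\label{Ys}\\
\dot g=N(1+sg)-\vartheta Np-\Big(1+\frac Ks\Big)g+a(1-\delta)g^2.\label{G}
\end{gather}
Also $\partial_z(\xi^3Rs)=3\sigma\xi^3R$. With $M(\xi)=\int_0^\xi R\,\xi'^2\dd\xi'$, this
gives
\begin{equation}\label{mass}
s=\frac{3\sigma M}{\xi^3R}>0 .
\end{equation}

We take $\Lambda_0\le\Lambda\le\Lambda_1:=a^{-4/5}$. The absolute constant
$\Lambda_0$ is chosen large first, and $a_*$ is chosen small afterwards. In
\S\ref{front}--\S\ref{shoot}, the constants $c,C$ are absolute, and $o(1)$ denotes a
quantity that tends to $0$ as $a\to0$, uniformly in $(\Lambda,\delta)$. Note that
$a\Lambda=o(1)$.

\subsection{The compression front}\label{front}

\begin{lem}\label{first}
For $0\le a\le a_*$, the function $g$ has a first zero $z_1$, and $\dot g(z_1)<0$. At
$z_1$ we have $\xi\ge7$ and
\[
q=p\asymp\Lambda,\quad K\asymp\xi^2\Lambda,\quad K^a=1+o(1),\quad
Y=(1+o(1))K+O(K_0),\quad\Pi\ge-1 .
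\]
\end{lem}

\begin{proof}
We divide the proof into three steps.

\smallskip
\textbf{1.} Let $\mathcal J$ be the largest interval $(-\infty,z_*)$ on which $g>0$,
$K<e^\Lambda$, and $z<\Lambda$. There $\int g\dd z\le2\Lambda$, so \eqref{ode} gives
$\frac13\le q\le2\Lambda$ and $0<p<q$. Hence $2s$, $K^a$, $N/\xi^2$, and $\vartheta$ all
equal $1+o(1)$.

For $\xi\le7$, the inequality $\dot q\le\xi^2q$ gives in turn $q\le C$, $g\le C\xi^2$,
$K\le CK_0$, and $p\le CK_0<\frac13$. So $\mathcal J$ contains this range. On the rest
of $\mathcal J$, the first equation of \eqref{ode} gives $\int q\dd z\le C\Lambda$. The
integrating factor in \eqref{Y} is therefore $1+o(1)$. Since $\dot K>0$, we obtain
\begin{equation}\label{YK}
Y=(1+o(1))K+O(K_0)\qquad\text{on }\mathcal J .
\end{equation}

\smallskip
\textbf{2.} As long as $\xi\ge7$ and $K\le1$, we have $Y\le2$ and $Nq\ge16$. Thus
\[
g=Nq-\frac Ys\ge\frac{Nq}2\ge\max\Big\{24q,\frac{\xi^2}7\Big\},\qquad\dot q\ge\frac g4 .
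\]
Hence $K$ reaches $1$ at some $z_0\in\mathcal J$ with $e^{2z_0}\le C\Lambda$, and
$q(z_0)\ge\frac14(\Lambda-C)\ge\frac\Lambda5$.

\smallskip
\textbf{3.} On $\mathcal J\cap[z_0,z_0+2]$, \eqref{YK} gives $K\le2Nq\le C\Lambda^2$.
Therefore
\begin{equation}\label{qdecay}
\int_{z_0}^zg\dd z'\le C\log\Lambda,\qquad q(z)=q(z_0)e^{-3(z-z_0)}+O(\log\Lambda).
\end{equation}
Suppose that $[z_0,z_0+2]\subset\mathcal J$. Since $q-p\le g$, there is
$z'\in[z_0,z_0+1]$ with $p(z')\ge q(z')-C\log\Lambda$. As $\dot p\ge-p/s\ge-\frac52p$,
\[
p(z'+1)\ge e^{-5/2}q(z')-C\log\Lambda>e^{-3}q(z')+C\log\Lambda\ge q(z'+1).
\]
This contradicts $g>0$. So $\mathcal J$ ends at some $z_1\le z_0+2$, and it can end only
because $g(z_1)=0$. The estimates on $(q,K,Y)$ follow from \eqref{YK} and
\eqref{qdecay}. We have $\Pi(z_0)\ge-1$, and $\Pi$ increases on $[z_0,z_1]$ by
\eqref{Y}. Finally, $\dot g(z_1)=N(1-\vartheta q)<0$.
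\end{proof}

\subsection{The shooting argument}\label{shoot}
For $a>0$, let $\mathscr A$ be the set of $\Lambda\in[\Lambda_0,\Lambda_1]$ for which
$g$ takes a positive value after $z_1$. It is relatively open. Let $\mathscr B$ be the
set of $\Lambda\in[\Lambda_0,\Lambda_1]\setminus\mathscr A$ for which the solution
ceases to exist at a finite value of $\xi$.

\begin{lem}\label{classes}
If $\Lambda\notin\mathscr A$, then after $z_1$ we have $g<0$ and $s\ge0.49$, and
$V:=-a\xi p$ is bounded. The set $\mathscr B$ is relatively open.
\end{lem}

\begin{proof}
Since $g\le0$, we have $q\le q(z_1)$. So $s\ge0.49$ and $0.9\le\vartheta\le2$. At a
later zero of $g$ we would have $\dot g=0$. Then $p=q$, $\dot p=\dot q$, and
$\vartheta q=1$ by \eqref{G}. It follows that $\dot q=1-3q<0$ and
\[
\ddot g=-N\Big(\vartheta-\frac{(1-\kappa)aq}{s^2}\Big)\dot q>0,
\]
which contradicts $g\le0$. Hence $g<0$.

The second equation of \eqref{ode} reads $\xi sV'=-(1-\kappa)V-R^{\gamma-2}R'$. As $R$
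is decreasing, $V$ is bounded. In the unknowns $(M,\Theta=R^\delta,V)$, the system is
\[
M'=\xi^2R,\qquad
\frac{\Theta'}\delta=R(V+\kappa\xi)-\frac{3\sigma M}{\xi^2},\qquad
\frac{3\sigma M}{\xi^2}V'=-(1-\kappa)RV-R^{\gamma-\delta}\frac{\Theta'}\delta .
\]
With $R=\Theta_+^{1/\delta}$, it is locally Lipschitz across $\Theta=0$. Thus
$\Lambda\in\mathscr B$ exactly when $\Theta'<0$ after $z_1$ until $\Theta$ reaches $0$
at a finite $\xi$. At that point $\Theta'=-3\sigma\delta M/\xi^2<0$. Since the zero
$z_1$ of $g$ is simple, this condition is open.
\end{proof}

\begin{lem}\label{weak}
$\Lambda_0\in\mathscr A$.
\end{lem}

\begin{proof}
First let $a=0$. Then $s=\frac12$, $\vartheta=1$, and $Y=K-K_0$, so
\[
\dot g=\xi^2\Big(1+\frac g2\Big)-2(K-K_0)-(1+2K)g .
\]
The right-hand side is positive at $g=-1$, so $g>-1$. If $g\le0$ for all $z>z_1$, then
the solution is global and $\dot g\ge\frac12\xi^2-2K(z_1)\to\infty$, which is absurd.
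Thus $g$ takes a negative value and later a positive one. By continuity, this persists
for small $a$, uniformly in $\delta\in[\frac23,1]$.
\end{proof}

\begin{lem}\label{strong}
$\Lambda_1\notin\mathscr A$.
\end{lem}

\begin{proof}
Suppose that $\Lambda=\Lambda_1$ and that $g$ has a next zero $z_2>z_1$. Then
$\dot g(z_2)\ge0$, so $p=q\le2$ at $z_2$ by \eqref{G}. We write $(\xi_1,q_1,K_1)$ for the
values at $z_1$. Now $K_0=o(1)$, and
\[
H:=aq_1K_1\asymp aq_1^2\xi_1^2\ge ca^{-3/5}.
\]
We divide the proof into three steps.

\smallskip
\textbf{1.} On $[z_1,z_1+1]$, as long as $-2\le g\le0$, we have $K\asymp K_1$ and
$q=q_1e^{-3(z-z_1)}+O(1)$. Thus $z_2$ is not reached, and $Y=(1+o(1))K$ by \eqref{Y}. At
a point where $g=-2$, \eqref{G} gives
\[
\dot g\ge N(1-2s)+\frac{2K-\vartheta Y}s>0,
\]
because $1-2s=a(2q-1+\delta)>0$. Hence $g>-2$ on the whole interval, and \eqref{Y}
yields $\Pi(z_1+1)\ge-1+caq_1K_1\ge cH$.

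\smallskip
\textbf{2.} Let $z_3=z_1+\frac13\log q_1$. On $[z_1+1,z_3+1]$, as long as $g\le0$,
$q\ge0$, and $\Pi>0$, identity \eqref{Y} gives $\dot\Pi\ge-Ca(\Pi+K_1)$. Since
$a\log q_1=o(1)$ and $aK_1\log q_1=o(H)$, we keep $\Pi\ge cH$. Using $K^a\le2$, we get
\[
Y\ge cH,\qquad p\ge\frac\Pi{s\xi^2K^a}\ge caq_1^{4/3}\ge ca^{-1/15}>4 .
\]
So $z_2$ is not reached. For $z\ge z_3$ we have
$q\le\frac13+q_1e^{-3(z-z_1)}\le\frac43$, and hence $sg\le-\frac12Y\le-cH$. Thus $q$
must vanish at some $z_4\le z_3+1$ with $z_4<z_2$. At $z_4$,
\[
Y-K\ge K^{-a\delta}\Pi-aK_1>1 .
\]

\smallskip
\textbf{3.} Let $W=(\kappa/s)^{2/3}Y-K$, so that $W(z_4)>1$. As long as $q\le0$ and
$W>1$, we have $s\ge\kappa$, $Y>1$, and $sg=Nsq-Y<-1$. Then $\dot q<-3q$. Since
$\delta\ge\frac23$, identity \eqref{Ys} gives
$\dot W\ge((\kappa/s)^{2/3}-1)\dot K\ge0$. Both conditions therefore persist, and $g<0$
for all $z\ge z_4$. This contradicts $g(z_2)=0$.
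\end{proof}

\subsection{Behavior at infinity}

\begin{proof}[Proof of Proposition \ref{profile}]
The sets $\mathscr A$ and $\mathscr B$ are disjoint and relatively open, and
$\mathscr A$ is neither empty nor the whole interval. So some $\Lambda$ lies in neither
set. The corresponding solution is global, with $g<0$ after $z_1$. From now on,
constants may depend on this solution, and $\xi$ is large. We divide the rest of the
proof into three steps.

\smallskip
\textbf{1.} By Lemma \ref{classes}, $p=O(\xi^{-1})$. By \eqref{mass} and $s\ge0.49$, we
have $R\le CM\xi^{-3}$, so
\[
Ns=3\sigma MR^{-\delta}\xi^{-1}\ge cM^{1-\delta}\xi^{3\delta-1}\ge c\xi .
\]
Write \eqref{G} as
\[
\dot g=\Gamma g+N(1-\vartheta p),\qquad\Gamma=Ns-1-\frac Ks+a(1-\delta)g .
\]
Since $-aq\le s$, we have $a|g|\le N(s+a|p|)$. As $1-\delta\le\frac13$, it follows that
$\Gamma\ge\frac12Ns$. Wherever $g\le-20$, we obtain $\dot g\le\frac14Nsg\le-cg^2$, which
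would force blow-up at a finite $\xi$. Hence $-20<g<0$.

\smallskip
\textbf{2.} It follows that $N\ge c\xi$, $q=p+g/N=O(\xi^{-1})$, and
$\Gamma=\kappa N(1+O(\xi^{-1}))$. We use the following fact, obtained by integrating
backward from infinity:
\begin{equation}\label{fact}
\dot h=\tilde\Gamma(h+f),\quad\tilde\Gamma\ge c\xi,\quad|h|\le C\xi^C
\qquad\Longrightarrow\qquad|h(z)|\le\sup_{z'\ge z}|f(z')| .
\end{equation}
With $h=g+\frac1\kappa$, it gives $g=-\frac1\kappa+O(\xi^{-1})$. So $K\asymp\zeta$ and
$N\asymp\zeta^{-1}$, where $\zeta=\xi^{-1/\kappa}$. The second equation of \eqref{ode}
becomes $\dot p=-(\frac1\kappa+O(\xi^{-1}))p+O(\zeta^2)$. Hence $p$ and $q$ are
$O(\zeta)$.

\smallskip
\textbf{3.} Put $(\hat K,\hat p)=(K,p)/\zeta$. Then $\zeta N=\hat K^{2\kappa-1}$ and
$q=\zeta(\hat p+g\hat K^{1-2\kappa})$. The system takes the form
\[
\partial_z(\hat K,\hat p)=\Phi_1(\zeta,g,\hat K,\hat p),\qquad
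\zeta\dot g=\Phi_2(\zeta,g,\hat K,\hat p),
\]
with $\Phi_1,\Phi_2$ smooth up to $\zeta=0$ and
$\partial_g\Phi_2=\kappa\hat K^{2\kappa-1}+O(\zeta)$. Suppose that the derivatives of $g$
up to order $j$ are bounded. Then those of $(\hat K,\hat p)$ up to order $j+1$ are
bounded. Moreover, $h=\partial_z^{j+1}g$ satisfies $h=O(\zeta^{-1})$ and
$\zeta\dot h=(\kappa\hat K^{2\kappa-1}+O(\zeta))h+O(1)$. By \eqref{fact}, $h$ is bounded.
Induction on $j$ completes the proof.
\end{proof}

\begin{rk}\label{noprofile}
At a zero of $g$, \eqref{G} gives $s\dot g=N(\kappa-(3\kappa+a-1)q+2aq^2)$. This is
positive for every $q$ if $(\gamma+5-4\delta)^2<16(\gamma+1-2\delta)$, and in particular
if $2\le\gamma\le10$. In that case $R$ is increasing and cannot decay.
\end{rk}

\section{The Linearized Problem in Lagrangian Coordinates}\label{s7}

From now on, $\frac23<\delta<1$ and $0<a\le a_*$ are fixed, and constants may depend on
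the profile. We may assume $a_*\le\frac1{100}$.

\subsection{Reformulation}
Label the particles by $y=(3M)^{1/3}$, and write $r=y\,\eta(t,y)$ and
$v=y\,\omega(t,y)$. We regard $(\eta,\omega)$ as radial functions of $\by\in\R^5$ with
$|\by|=y$; compare the use of $u/r$ and $v/r$ in \cite{HL1}. Then $u=y\eta_t$ and
$\rho^{-1}=\eta^2(\eta+\by\cdot\nabla\eta)$. The relation $u=v-w$ and \eqref{eqv} become
\begin{equation}\label{lag}
\eta_t=\omega+\rho^{\delta+1}\eta^3\big(\eta\Delta\eta+2|\nabla\eta|^2\big),\qquad
\omega_t=\rho^{\gamma-\delta}(\eta_t-\omega).
\end{equation}
This system is invariant under
\[
\mathcal S_\lambda(\eta,\omega)(t,\by)
=(\lambda^{-a/3}\eta,\lambda^{1-a/3}\omega)(\lambda t,\lambda^\sigma\by),
\]
and the self-similar solution $(\eta^*,\omega^*)$ is fixed by $\mathcal S_\lambda$. Let
$d=|t|+y^{1/\sigma}$. The function $M(\xi)/\xi^3$ is smooth in $\xi^2$ and comparable to
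$(1+\xi)^{-a/\kappa}$. Proposition \ref{profile} therefore gives
$d\asymp|t|+r^{1/\kappa}$ and
\begin{equation}\label{symbol}
\eta^*\asymp d^{a/3},\qquad\rho^*\asymp d^{-a},\qquad
|\partial_t^i\nabla^j\eta^*|+d\,|\partial_t^i\nabla^j\omega^*|
\le C_{ij}d^{a/3-i-\sigma j}.
\end{equation}
Here the bounds with $i\ge1$ follow from those with $i=0$ and \eqref{lag}.

Let $k^*=(\rho^*)^{\gamma-\delta}\asymp d^{-1}$, and define $Z=(\phi,\psi)$ by
\[
\eta=\eta^*+\phi,\qquad\omega=\omega^*+k^*\phi+\psi .
\]
The term $k^*\phi$ removes $\phi_t$ from the linear part of the second equation. Thus
\eqref{lag} becomes
\begin{equation}\label{lin}
\begin{aligned}
\phi_t&=\mathsf a\Delta\phi+\mathsf b_1\cdot\nabla\phi+\mathsf c_1\phi+\psi+f_1,\\
\psi_t&=-k^*\psi+\mathsf b_2\cdot\nabla\phi+\mathsf c_2\phi+f_2,
\end{aligned}
\end{equation}
where $F=(f_1,f_2)$ is a remainder $\mathcal N(Z)$, at least quadratic in
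$(\phi,\nabla\phi,\Delta\phi,\phi_t,\psi)$. By \eqref{symbol},
$\mathsf a\asymp d^{2\sigma-1}$, $\mathsf b_i=O(d^{\sigma-i})$, and
$\mathsf c_i=O(d^{-i})$. Each derivative $\partial_t$ or $\nabla$ of a coefficient costs
a factor $d^{-1}$ or $d^{-\sigma}$, respectively.

\subsection{Weighted Schauder estimates}
Let $Q=[t_0,t_1]\times\R^5$ with $t_1<0$. For $(t,\by)\in Q$ and $d=d(t,\by)$, consider
$f(t+d\,t',\by+d^\sigma\by')$ as a function of $(t',\by')$, on the set where
$|t'|,|\by'|\le\frac1{100}$ and the argument lies in $Q$. Let $\|f\|_{l,m}$ be the
supremum over $(t,\by)$ of $d^{-m}$ times the $C^l$-norm of this function. For
$0<\beta\le\frac12$ and $m=\frac a3+\beta<1$, put
\[
\|Z\|_\beta=\|\phi\|_{9/4,m}+\|\psi\|_{1/4,m-1},\qquad
\|F\|_\beta=\|f_1\|_{1/4,m-1}+\|f_2\|_{1/4,m-2}.
\]
The purely spatial version of the first norm is used for $Z(t_0)$. On corresponding time
intervals, $\|\mathcal S_\lambda Z\|_\beta=\lambda^\beta\|Z\|_\beta$, and the forcing
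scales in the same way.

\begin{lem}\label{schauder}
For radial $Z(t_0)$ and $F$ of finite norm, the linear system \eqref{lin} has a unique
solution with $\|Z\|_\beta<\infty$. It is radial, and
\begin{align}
\|Z\|_\beta&\le C\Big(\|Z(t_0)\|_\beta+\|F\|_\beta
+\sup_{Q\cap\{y\le L|t|^\sigma\}}d^{-m}|\phi|\Big),\label{est1}\\
\|Z\|_\beta&\le C(t_0/t_1)\big(\|Z(t_0)\|_\beta+\|F\|_\beta\big).\label{est2}
\end{align}
The constants $C$ and $L$ in \eqref{est1} are independent of $t_0$ and $t_1$.
\end{lem}

\begin{proof}
We divide the proof into three steps.

\smallskip
\textbf{1.} Let $\psi_t+k^*\psi=h$, and use Duhamel's formula. We have $k^*>0$ and
$d_t=-1$. Since $m<1$,
\[
\int_{t_0}^td^{m-2}\dd t'\le Cd^{m-1},\qquad\int_{t_0}^t|\nabla k^*|\dd t'\le Cd^{-\sigma}.
\]
These bounds control $\psi$ and its spatial H\"older quotients, because $d$ is larger at
earlier times. The equation itself controls $\psi_t$. Thus
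\[
\|\psi\|_{1/4,m-1}\le C\big(\|\psi(t_0)\|_{1/4,m-1}+\|h\|_{1/4,m-2}\big).
\]
After the rescaling that defines the norms, the first equation of \eqref{lin} is
uniformly parabolic with uniformly smooth coefficients. We apply the local Schauder
estimates, in the interior and up to the initial time \cite[Ch.~IV]{LSU}, and absorb the
$C^{1/4}$-norms of $(\phi,\nabla\phi)$ by interpolation. This gives
\begin{equation}\label{est0}
\|Z\|_\beta\le C\Big(\|Z(t_0)\|_\beta+\|F\|_\beta+\sup_Qd^{-m}|\phi|\Big).
\end{equation}

\smallskip
\textbf{2.} If $y>L|t|^\sigma$, integrate $|\phi_t|\le\|Z\|_\beta d^{m-1}$ from the time
$\max\{t_0,-(y/L)^{1/\sigma}\}$ to $t$. This interval has length at most
$L^{-1/\sigma}d$. The resulting term $CL^{-1/\sigma}\|Z\|_\beta$ is absorbed in
\eqref{est0} when $L$ is large, which proves \eqref{est1}. Integrating from $t_0$
instead and using Gr\"onwall's inequality proves \eqref{est2}, and hence uniqueness.

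\smallskip
\textbf{3.} These estimates are uniform if the terms involving $\mathsf b_i$ and
$\mathsf c_i$, and the term $\psi$ in the first equation, are multiplied by a parameter
in $[0,1]$. By the method of continuity, it suffices to solve
$\phi_t=\mathsf a\Delta\phi+f_1$ and the ODE $\psi_t=-k^*\psi+f_2$. For the former, solve
Dirichlet problems on expanding balls. Since $\mathsf a$ is bounded on $Q$, a multiple of
$e^{Ct}(1+y^2)^{m/(2\sigma)}$ is a barrier. The local Schauder estimates allow us to pass
to the limit.
\end{proof}

\subsection{The unstable directions}
Let $\mathscr X$ be the Banach space of radial data at $t=-1$ with finite norm
$\|\cdot\|_{1/2}$. For $Z_0\in\mathscr X$, let $Z$ solve \eqref{lin} with $F=0$ and
$Z(-1)=Z_0$, and define
\[
\mathcal TZ_0=(\mathcal S_{1/2}Z)(-1).
\]
By scale invariance, $\mathcal T^jZ_0=(\mathcal S_{2^{-j}}Z)(-1)$.

\begin{lem}\label{spectral}
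There are $\beta\in(0,\frac12)$, $\beta'>0$, and a projection $\mathcal P$ of finite rank
that commutes with $\mathcal T$, such that $\mathcal T$ is invertible on its range and
\begin{equation}\label{dich}
\|\mathcal T^j(1-\mathcal P)\|\le C2^{-j(\beta+\beta')},\qquad
\|\mathcal T^{-j}\mathcal P\|\le C2^{j(\beta-\beta')}\qquad(j\ge0).
\end{equation}
Moreover, $\mathcal P$ maps some space $\mathscr F$ of radial $C^\infty_{\rm c}$ data
bijectively onto its range.
\end{lem}

\begin{proof}
Let $[Z_0]_j$ be the supremum in \eqref{est1}, with weight exponent $\frac12$, on the
time interval $[-1,-2^{-j}]$. Then
\begin{equation}\label{ly}
\|\mathcal T^jZ_0\|_{\mathscr X}\le C2^{-j/2}\big(\|Z_0\|_{\mathscr X}+[Z_0]_j\big),
\end{equation}
with $C$ independent of $j$. The supremum is over a compact set. By \eqref{est2} and the
Arzel\`a--Ascoli theorem, the unit ball of $\mathscr X$ is totally bounded for
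$[\,\cdot\,]_j$. So its image under $\mathcal T^j$ is covered by finitely many sets of
diameter $C2^{-j/2}$. By Nussbaum's formula \cite{Nus}, the essential spectral radius of
$\mathcal T$ is at most $2^{-1/2}$. The spectrum outside the disk of this radius thus
consists of isolated eigenvalues of finite multiplicity. Choose $\beta\in(0,\frac12)$ so
that none has modulus $2^{-\beta}$, and let $\mathcal P$ be the spectral projection onto
those of larger modulus. This gives \eqref{dich}.

Given $Z_0\in\mathscr X$, cutting off and mollifying produces radial
$Z_n\in C^\infty_{\rm c}$, bounded in $\mathscr X$, that converge to $Z_0$ locally
uniformly. By compactness and uniqueness, $[Z_n-Z_0]_j\to0$ for each $j$. Hence
\eqref{dich} and \eqref{ly} give
\[
\limsup_{n\to\infty}\|\mathcal P(Z_n-Z_0)\|_{\mathscr X}\le C2^{j\beta}2^{-j/2}
\qquad\text{for every }j .
\]
So the image of the radial $C^\infty_{\rm c}$ data is dense in the finite-dimensional
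range of $\mathcal P$, and therefore equals it.
\end{proof}

\section{Finite-Time Implosion with Far-Field Vacuum}\label{s8}

We now prove Theorem \ref{blow}(ii), with $\beta$ as in Lemma \ref{spectral}. The initial
time is $t_0=-\tau_0$, and the implosion will occur at $t=0$. We fix $\epsilon>0$ small,
and then $\tau_0\in(0,1)$ small depending on $\epsilon$. Unless stated otherwise,
constants are independent of both.

\subsection{The initial data}
The parameter $\cc$ ranges over the ball
\[
\mathbb B=\{\cc\in\mathscr F:\ \|\cc\|_{\mathscr X}\le\epsilon^{3/2}\tau_0^\beta\}.
\]
Let $Z(t_0)=\mathcal S_{\tau_0}^{-1}\cc$. It is smooth, it is supported in
$\{y\le C\tau_0^\sigma\}$, and $\|Z(t_0)\|_\beta\le C\epsilon^{3/2}$. The corresponding
$(\eta,\omega)$ define smooth Eulerian functions $\rho^\cc>0$, $v^\cc$, and
$u^\cc=v^\cc-(\rho^\cc)^{\delta-2}\rho^\cc_r$.

Fix a compact interval $I\subset(0,\infty)$ that contains a neighborhood of the closure
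of all positions, for $-1\le t<0$, of the particles $\frac12\le y\le5$ of the self-similar
solution. Fix a smooth compactly supported function $\chi_0$ with values in $[0,1]$,
equal to $1$ on $[0,\max I]$, and a number $\varsigma\in(3,\frac1{1-\delta})$. Set
\[
\rho_0=\chi_0\rho^\cc+(1-\chi_0)(1+r^2)^{-\varsigma/2},\qquad u_0=\chi_0u^\cc .
\]
These data satisfy \eqref{data}. On the support of $\chi_0$, their energy density is at
most $C(1+r^{-(1+a\delta)/\kappa})$, and $(1+a\delta)/\kappa<3$. So $\mathcal E(t_0)\le C$,
uniformly in $\cc$ and $\tau_0$. Let $(\rho,u)$ be the regular solution given by
Proposition \ref{known}(i). Define $(\eta,\omega)$ and $Z$ from it for $y\le5$ and $t<0$,
as long as it exists.

\subsection{Estimates away from the origin}

\begin{lem}\label{annulus}
As long as the solution exists and $t<0$, we have $\rho\le C$ for $y\ge1$, and
\[
\|\phi\|_{C^{9/4}}+\|\psi\|_{C^{1/4}}\le\epsilon^2\qquad\text{on }\{1\le y\le4\}.
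\]
\end{lem}

\begin{proof}
The energy bound and Lemma \ref{point} show that $\rho$ is bounded in
$L^\infty_tH^1(I)$, and $\rho_t=-r^{-2}(r^2\rho u)_r$ in $L^\infty_tH^{-1}(I)$. By
interpolation, $\rho$ is bounded in the parabolic space $C^{1/2}$ on $I$. Hence
$\rho\ge c$ on $I$ for small $\tau_0$, and the bound on $\int\mathcal D\dd t$ controls $u$
in $L^2_tH^1(I)$. The particles $\frac12\le y\le5$ therefore move by at most
$C|t-t'|^{1/2}$ between times $t'$ and $t$, and they stay in $I$. Lemma \ref{point} now
gives $\rho\le C$ for $y\ge1$.

On $\{\frac12\le y\le5\}$, it follows that $\rho$, $\eta$, and
$\eta_y=(\rho^{-1}\eta^{-2}-\eta)/y$ are bounded in $C^{1/2}$, and that $u$ is bounded in
$L^2_tC^{1/2}_y$. The ODE $v_t=k(u-v)$ then bounds $\omega$ in $C^{1/2}$. The Schauder
estimate for the first equation of \eqref{lag} bounds $\eta$ in $C^{5/2}$ on
$\{1\le y\le4\}$. On this set, $(\phi,\nabla\phi,\nabla^2\phi,\phi_t,\psi)$ is thus bounded
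in $C^{1/2}$ and vanishes at $t_0$. By interpolation, its $C^{1/4}$-norm is
$O(\tau_0^{1/8})$.
\end{proof}

\subsection{Continuous dependence on the parameter}

\begin{lem}\label{cont}
Let $t_1<0$, and let $\mathbb B'\subset\mathbb B$ be a set of parameters whose solutions
exist on $[t_0,t_1]$ with uniformly bounded densities. Then, on
$[t_0,t_1]\times\{y\le4\}$, the pair $(\eta,\omega)$ is bounded in $C^{7/3}\times C^{1/3}$
and depends continuously on $\cc\in\mathbb B'$ in $C^{9/4}\times C^{1/4}$.
\end{lem}

\begin{proof}
Here constants may depend on $\tau_0$, $t_1$, and the density bound. By Lemma \ref{crit}
and Proposition \ref{known}(iii), all norms in Definition \ref{reg} are bounded uniformly
on $\mathbb B'$. We divide the proof into two steps.

\smallskip
\textbf{1.} Since $\bu\in L^2_tH^4$, the flow map is locally bounded in
$C^{1/2}_tC^{2,1/2}_y$. So $\eta(t,y)=\int_0^1r_y(t,\lambda y)\dd\lambda$ and $\rho$ are
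bounded in $C^{1/2}_tC^{1,1/2}_y$. Since $\bu\in L^\infty_tH^3$ and
$\bu_t\in L^\infty_tH^1$, the gradient $\nabla\bu$ is bounded in $C^{1/3}$. Hence so are
$u/r$ and $\eta_t=\eta u/r$. The second equation of \eqref{lag} then bounds $\omega$ in
$C^{1/3}$, and the first bounds $\Delta\eta$ in $C^{1/3}$. As $\eta$ is radial,
$\eta_y/y=\int_0^1\Delta\eta(t,\lambda y)\lambda^4\dd\lambda$. Thus $\nabla^2\eta$ is
bounded in $C^{1/3}$ as well.

\smallskip
\textbf{2.} Take two solutions, and let $(\tilde l,\tilde\bu,\tilde\bv)$ be the difference
of their triples $(\log\rho,\bu,\bv)$. It is compactly supported at $t_0$. The equations
\begin{gather*}
\Dt\log\rho=-\diver\bu,\qquad\Dt\bv=-k\bw,\\
\Dt\bu=\nu\Delta\bu+\bw\cdot\nabla\bu+(\delta-1)\bw\diver\bu-k\bw
\end{gather*}
show that it stays in $L^2$ and that $\tilde l$ stays bounded. In particular,
$|\nu_1-\nu_2|\le C\nu_2|\tilde l|$ and $|k_1-k_2|\le C|\tilde l|$. We have $\nu\ge c$, and
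the following norms are bounded uniformly in time:
\[
\|(\nabla\bu,\bw,\nabla\nu,\nabla\log\rho)\|_{L^\infty},\qquad
\|(\nabla\bv,\nu\Delta\bu)\|_{L^3}.
\]
Subtract the equations and test with $(\tilde l,\tilde\bv,\tilde\bu)$. Using
$\|\tilde\bu\|_{L^6}\le C\|\nabla\tilde\bu\|_{L^2}$, we obtain
\[
\frac{\rm d}{{\rm d}t}\|(\tilde l,\tilde\bu,\tilde\bv)\|_{L^2}^2
+c\|\nabla\tilde\bu\|_{L^2}^2\le C\|(\tilde l,\tilde\bu,\tilde\bv)\|_{L^2}^2 .
\]
So $(\bu,\bv)$ depend continuously on $\cc$ in $L^2$, and hence locally uniformly. The same
follows for the flow maps. Interpolation with Step 1 finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{blow}(ii)}
We divide the proof into four steps.

\smallskip
\textbf{1. One dyadic time interval.}
Let $\chi(y)$ be a smooth function equal to $1$ for $y\le2$ and to $0$ for $y\ge3$. Let
$n(\cc,t)$ be the norm $\|\chi Z\|_\beta$ on $[t_0,t]$, and let $n=\infty$ if the solution
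does not exist up to time $t$. By the higher regularity in Lemma \ref{cont}, $n$ is
continuous in $t$ on the interval of existence. Also $n(\cc,t_0)\le C\epsilon^{3/2}$.

The function $\chi Z$ solves \eqref{lin}, where $F$ is $\chi\mathcal N(Z)$ plus commutator
terms supported in $\{2\le y\le3\}$. Since $d^\beta\le C$ on the support of $\chi$, Lemma
\ref{annulus} gives
\begin{equation}\label{force}
\|F\|_\beta\le C(n^2+\epsilon^2)
\end{equation}
as long as $n$ is below a fixed small constant. In that case $\rho\le C(1+|t|^{-a})$
everywhere, so Lemma \ref{crit} and Proposition \ref{known}(iii) exclude breakdown at a
negative time.

Let $t_j=2^{-j}t_0$, and suppose that $n(\cc,t_j)\le3\epsilon$. For $t\in[t_j,t_{j+1}]$,
\eqref{est2} and \eqref{force} give $n\le C(\epsilon+n^2)$. By continuity, the solution
exists up to $t_{j+1}$, and
\begin{equation}\label{step}
n(\cc,t_{j+1})\le C\epsilon,\qquad\|F\|_\beta\le C\epsilon^2\quad\text{on }[t_0,t_{j+1}].
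\end{equation}

\smallskip
\textbf{2. The discrete equation.}
Let $Z_j=(\mathcal S_{|t_j|}(\chi Z))(-1)$, so that $Z_0=\cc$. If $n(\cc,t_j)\le3\epsilon$,
then
\begin{equation}\label{disc}
Z_{j+1}=\mathcal TZ_j+G_j,\qquad\|G_j\|_{\mathscr X}\le C\epsilon^2|t_j|^\beta .
\end{equation}
Here $G_j$ is the contribution of the forcing on $[t_j,t_{j+1}]$. Its bound follows from
\eqref{est2} and \eqref{step}, since $\|\cdot\|_{1/2}\le C\|\cdot\|_\beta$ on the rescaled
interval $[-1,-\frac12]$.

We claim that $\min\{n(\cdot,t_j),3\epsilon\}$ is continuous on $\mathbb B$ for each $j$.
This is clear for $j=0$. Assume it for $j$. On the open set $\{n(\cdot,t_j)<3\epsilon\}$,
Step 1 and Lemma \ref{cont} show that $n(\cdot,t_{j+1})$ and $G_j$ are continuous. At the
other points, the claim for $j+1$ follows from $n(\cdot,t_{j+1})\ge n(\cdot,t_j)$.

\smallskip
\textbf{3. Choice of the parameter.}
Fix a continuous function $\zeta$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to
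$0$ on $[2,\infty]$. Put $\zeta_j=\zeta(n(\cc,t_j)/\epsilon)$, and define
$\mathcal G(\cc)\in\mathscr F$ by
\[
\mathcal P\mathcal G(\cc)=-\sum_{j\ge0}\zeta_j\,\mathcal T^{-j-1}\mathcal PG_j ,
\]
where terms with $\zeta_j=0$ are omitted. Each term is continuous in $\cc$. By
\eqref{dich} and \eqref{disc}, the series converges uniformly, and
$\|\mathcal G(\cc)\|_{\mathscr X}\le C\epsilon^2\tau_0^\beta$. So $\mathcal G$ maps
$\mathbb B$ into itself, and Brouwer's theorem provides a fixed point $\cc$.

\smallskip
\textbf{4. Closing the estimates.}
For this $\cc$, we show by induction that $n(\cc,t_J)\le\epsilon$ for all $J$. This holds
for $J=0$. If it holds for $J$, then $\zeta_i=1$ for $i\le J$. For $j\le J+1$, equation
\eqref{disc} and the fixed point relation give
\[
Z_j=\mathcal T^j(1-\mathcal P)\cc+\sum_{i<j}\mathcal T^{j-i-1}(1-\mathcal P)G_i
-\sum_{i\ge j}\zeta_i\mathcal T^{j-i-1}\mathcal PG_i .
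\]
Hence $\|Z_j\|_{\mathscr X}\le C\epsilon^{3/2}|t_j|^\beta$ by \eqref{dich}. Apply
\eqref{est2}, with weight exponent $\frac12$, on each rescaled interval $[t_j,t_{j+1}]$.
It yields
\[
|\chi\phi|\le C\epsilon^{3/2}d^{a/3+\beta}\qquad
\text{for }y\le L|t|^\sigma\text{ and }t_0\le t\le t_{J+1}.
\]
Now \eqref{est1} and \eqref{step} give $n(\cc,t_{J+1})\le C\epsilon^{3/2}\le\epsilon$, which
completes the induction.

Thus the regular solution exists on $[t_0,0)$, with $\|\chi Z\|_\beta\le\epsilon$.
Consequently, as $\tau\to0$, the functions $\mathcal S_\tau Z$ and the derivatives
$\nabla$ and $\partial_t$ of their first components are $O(\tau^\beta)$ at time $-1$, locally
uniformly in $\by$. Since $r=y\eta$, $\rho^{-1}=\eta^2(\eta+y\eta_y)$, and $u=y\eta_t$,
this is the convergence stated in Theorem \ref{blow}(ii), after a translation in time with
$T=\tau_0$. Finally, $R(0)>0$, $U\not\equiv0$, and $\kappa<1$, so both the density and the
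velocity become unbounded. \qed

\end{document}
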